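\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem~\ref{thm:main}}
\newtheorem*{thmB}{Theorem~\ref{thm:parted}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title[Exotic cyclic actions with the same fixed-point set]{Exotic cyclic actions on the four-sphere\\ with the same fixed-point set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Meier and Scott asked whether a smooth cyclic action on $S^4$ is determined by the knot type of its fixed-point set. We show that it is not, even when the action is also known up to homeomorphism. For all $n\geq2$ and $k\geq2$, we construct $k$ smooth $\Z_n$--actions on the standard $S^4$ that fix the same smooth two-sphere and are conjugate by homeomorphisms, but no two of which are conjugate by a diffeomorphism. In particular, $S^4$ carries exotic orientation-preserving actions of every prime order.

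We also construct an involution of $S^1\times B^3$ with no equivariant non-separating $3$--ball. Thus actions on $4$--dimensional $1$--handlebodies need not be parted, and an invariant boundary-parallel disk need not be equivariantly boundary-parallel.
\end{abstract}

\maketitle

\section{Introduction}

A finite group acting smoothly on $S^3$ acts linearly. On $S^4$ this fails already for cyclic groups, because the fixed two-sphere can be knotted~\cite{Gif66,Gor74}. Meier and Scott~\cite{MS25} single out the \emph{linearly parted} actions on $4$--dimensional $1$--handlebodies, for which they prove a Laudenbach-Po\'enaru theorem, and they ask how the remaining actions might be understood. Their last question is whether a smooth $\Z_p$--action on $S^4$ is determined by the knot type of its fixed-point set~\cite[Question~6.6]{MS25}.

We answer this question in the negative for every order. Moreover, the smooth type of the fixed knot and the topological type of the action do not determine the action even when taken together.

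\begin{thmA}
Let $n\geq2$.
\begin{enumerate}
\item For every $k\geq2$, there are a smooth $2$--knot $K\subset S^4$ and $k$ smooth, semi-free $\Z_n$--actions on $S^4$, each with fixed-point set $K$, that are pairwise topologically equivalent and pairwise smoothly inequivalent.
\item There are infinitely many smooth, semi-free $\Z_n$--actions on $S^4$, each fixing a two-sphere, that are pairwise topologically equivalent and pairwise smoothly inequivalent.
\end{enumerate}
\end{thmA}

Deleting an invariant ball about a fixed point gives the same phenomenon on $B^4$, with linear action on the boundary. So the linear parting hypothesis in the uniqueness theorem of~\cite{MS25} cannot be traded for control of both the fixed disk and the topological type.

An exotic free involution of $S^4$ was found by Fintushel and Stern~\cite{FS81}, but it reverses orientation. Exotic orientation-preserving cyclic actions are known on larger manifolds~\cite{FSS09,JT26}. The smallest examples we know of are the involutions of $\mathbb{CP}^2$ obtained from Miyazawa's exotic projective planes~\cite{Miy23} by Hughes, Kim and Miller~\cite{HKM24}. Miyazawa also constructed involutions of homotopy $4$--spheres that preserve no metric of positive scalar curvature, and his invariant has been studied further in~\cite{Kuh26,BM26}. For related recent work on $S^4$, see~\cite{BCC25,KPT26}. We know of no earlier exotic orientation-preserving action of prime order on $S^4$.

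Our obstruction is Miyazawa's real Seiberg-Witten degree, and we rely on his gluing theorem and on his computation for the pretzel knot $P(-2,3,7)$. We apply the degree to irregular covers of the orbit space, where it detects a modification along a loop of order four that does not change the homeomorphism type. The modification also changes the fixed knot, so a second idea is needed for part~(1). We realize one connected sum of knots as a fixed-point set in two ways: the group can preserve each summand of the fiber of the knot, or it can permute these summands. The orbit space remembers which of the exotic summands are permuted, and the fixed knot does not.

The actions in Theorem~\ref{thm:main} are not topologically linear, and we do not settle the Unknot Linearization Conjecture~\cite[Conjecture~6.1]{MS25}.

The same cut-and-paste operation, with no gauge theory, answers Questions~6.3 and~5.3 of~\cite{MS25} in the negative. It also shows that an action on a $1$--handlebody need not be parted.

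\begin{thmB}
\leavevmode
\begin{enumerate}
\item There is a smooth, orientation-preserving involution of $S^1\times B^3$ with no equivariant, neatly embedded, non-separating $3$--ball. In particular, it is not parted.
\item There is a linear involution of $B^4$ with an invariant, boundary-parallel disk that is not equivariantly boundary-parallel.
\end{enumerate}
\end{thmB}

The closest earlier result here is due to Gabbard~\cite{Gab24}, who excluded \emph{invariant} balls for certain involutions.

\subsection*{Organization}
Section~\ref{sec:background} fixes conventions and states what we need about the degree. In Section~\ref{sec:satellites}, we introduce equivariant satellites and construct the companion knot that creates exotic behavior. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:parted} in Section~\ref{sec:parted}. Section~\ref{sec:questions} lists what remains open.

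\section{Background on cyclic actions and the real degree}
\label{sec:background}

Manifolds are smooth and oriented, and actions preserve orientation. Two actions are \emph{smoothly} (respectively, \emph{topologically}) \emph{equivalent} if their images are conjugate by a diffeomorphism (respectively, a homeomorphism). We allow the conjugating map to reverse orientation.

A \emph{knot action} of $\Z_n$ is an action on the standard $S^4$ that fixes an oriented two-sphere, is free elsewhere, and whose preferred generator rotates the normal planes of this sphere through $2\pi/n$. A knot action of the trivial group is just a $2$--knot.

The exterior $E(Q)$ of a $2$--knot $Q$ has boundary $S^1\times S^2$, where $S^1$ is the meridian. For a knot $Q$ and a knot action $\rho$, put
\[
X(Q)=E(Q)\cup(S^1\times B^3),\qquad X(\rho)=\bigl(E(\Fix\rho)/\rho\bigr)\cup(S^1\times B^3).
\]
These manifolds do not depend on the gluing~\cite{LP72}. Hence smoothly equivalent actions have diffeomorphic $X(\rho)$.

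\subsection{The real degree}

Let $\iota$ be an involution of a closed, connected $4$--manifold $Z$. A \emph{real spin$^c$ structure} is a spin$^c$ structure together with an antilinear involution of the spinor bundle that covers $\iota$ and respects Clifford multiplication. Suppose that $b_2(Z)=0$ and that $\iota$ acts trivially on $H^1(Z;\R)$. Then the real Bauer-Furuta invariant is represented by a map between spheres of equal dimension, and the absolute value of its degree is an invariant $|\deg(Z)|$ of these data~\cite{Miy23}. For a $2$--knot $Q$ whose double branched cover is a homology sphere, $|\deg(Q)|$ denotes the degree of that cover. We use three facts.

\smallskip\noindent\textbf{(D1)} \emph{The degree is odd, and it equals $1$ if $Z$ has an invariant metric of positive scalar curvature.}

Indeed, the map commutes with the change of sign on spinors, and it has degree $\pm1$ on the fixed set of that symmetry. The second statement follows from the Weitzenb\"ock formula.

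\smallskip\noindent\textbf{(D2)} \emph{Let $Z=Z_0\cup_Y Z_1$ be an invariant decomposition. Assume that $Z_0$, $Z_1/\iota$ and $Y/\iota$ are connected, and that $\iota$ acts trivially on the real first cohomology of $Z_0$, $Z_1$ and $Y$. Then the invariant of $Z$ is the pairing of the relative invariants of $Z_0$ and $Z_1$ over the real Floer homotopy type of $Y$}~\cite[Section~2.3]{Miy23}.

We only use this when $Y$ has an invariant metric of positive scalar curvature. The Floer homotopy type is then a sphere~\cite{Man03,KMT24}, so the relative invariants lie in stable stems whose dimensions add up to zero. Their product is nonzero by (D1), so both are integers $d(Z_i)$, defined up to sign, and
\begin{equation}\label{eq:glue}
|\deg(Z)|=|d(Z_0)|\cdot|d(Z_1)|.
\end{equation}

\smallskip\noindent\textbf{(D3)} \emph{The $2$--twist spin of $P(-2,3,7)$ has degree $3$.}

This is a case of the computation in~\cite[Section~4]{Miy23}, which gives degree $3$ for the $k$--twist $\alpha$--roll spin of this knot whenever $k+2\alpha\equiv2\pmod4$.

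\subsection{Free involutions}

Let $X$ be closed and connected, and let $\varepsilon\colon\pi_1(X)\to\Z_2$ be onto. We call $(X,\varepsilon)$ \emph{admissible} if $X$ and the corresponding double cover both have the rational homology of $S^1\times S^3$. The degree is then defined for the double cover and its deck involution; this is the setting of Nakamura's $\mathrm{Pin}^-(2)$--monopoles~\cite{Nak13}.

The real spin$^c$ structures, if there are any, form a torsor over the twisted cohomology group $H^2(X;\Z_\varepsilon)$, which is finite. One exists if $X$ is spin and $\varepsilon$ lifts to $\Z_4$. To see this, pull back a spin structure to the double cover and twist it by the $\Z_4$--cover. The deck involution then has a lift of order four, which we compose with the quaternionic structure.

\begin{definition}
For admissible $(X,\varepsilon)$, let $\Delta(X,\varepsilon)$ be the largest degree of the double cover, over all real spin$^c$ structures and both orientations. Put $\Delta=0$ if there is no real spin$^c$ structure.
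\end{definition}

By (D1), $\Delta\geq1$ whenever a real spin$^c$ structure exists.

\section{Equivariant satellites}
\label{sec:satellites}

\begin{definition}
Let $\gamma$ be an oriented, framed loop in the interior of a $4$--manifold $W$, and let $Q$ be a $2$--knot. The \emph{satellite} of $W$ along $\gamma$ with companion $Q$ is
\[
W(\gamma,Q)=(W\setminus\nu(\gamma))\cup_{S^1\times S^2}E(Q),
\]
where the meridian of $Q$ is glued to a push-off of $\gamma$. We say that $Q$ has been \emph{inserted} along $\gamma$.
\end{definition}

This is the classical satellite construction for $2$--knots. Homotopic framed $1$--manifolds in a $4$--manifold are isotopic, so only the framed homotopy class of $\gamma$ matters. We recall two standard facts.

\smallskip\noindent\textbf{(S1)} If $\gamma$ is a meridian of a surface $K\subset W$, with the product framing, then inserting $Q$ turns $(W,K)$ into $(W,K\#Q)$.

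\smallskip\noindent\textbf{(S2)} If $\gamma$ is null-homotopic, then it has a \emph{trivial} framing, with which it is isotopic to a product-framed meridian of a small unknot in a ball. With this framing, $W(\gamma,Q)\cong W$ rel-boundary. If $W$ is spin, only one of the two framings is trivial.

\subsection{Adding summands to a fixed knot}

\begin{lemma}\label{lem:sum}
Let $d$ divide $n$. Let $\sigma$ be a knot action of $\Z_n$ fixing $K$, and let $\rho$ be a knot action of $\Z_d$ fixing $J$. There is a knot action $\sigma*\rho$ of $\Z_n$ that fixes $K\#(\#^{n/d}J)$. Its restriction to $\Z_d$ is the equivariant connected sum of $\sigma|_{\Z_d}$ with $n/d$ copies of $\rho$.
\end{lemma}

\begin{proof}
Take coordinates $(z,y)\in\C^2$ near a point of $K$, with $K=\{z=0\}$ and with $\Z_n$ rotating $z$. The loop
\[
\ell=\{(e^{i\theta},e^{id\theta}):\theta\in\R\}
\]
is invariant under $\Z_d$, and its $\Z_n$--orbit consists of $n/d$ disjoint loops. It is $\Z_d$--equivariantly isotopic to the round meridian $\{(e^{i\theta},0)\}$. Give it the invariant framing that corresponds to the product framing.

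Remove a neighborhood of the orbit of $\ell$ and glue in $\Z_n\times_{\Z_d}E(J)$, where $\Z_d$ acts on $E(J)$ by $\rho$. The actions match along the boundary, since on both sides $\Z_d$ rotates the first factor of $S^1\times S^2$.

In the quotient by $\Z_d$, each of the $n/d$ framed loops is homotopic to a meridian. So the loops are simultaneously and $\Z_d$--equivariantly isotopic to disjoint round meridians. Both claims now follow from (S1), which also shows that the ambient manifold is still $S^4$.
\end{proof}

When $d=1$, the new action freely permutes $n$ copies of $E(J)$, and $J$ is not required to have any symmetry.

\subsection{The companion}

The next knot is built with Montesinos twins~\cite{Mon83}, in the manner of Plotnick~\cite{Plo84}. The use of a doubled twist to recognize $S^4$ is similar to an argument in~\cite{HKM24}.

\begin{lemma}\label{lem:R}
There is a $2$--knot $R$ in the standard $S^4$, with meridian $w$, such that:
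\begin{enumerate}
\item the infinite cyclic cover of $E(R)$ is acyclic;
\item $\pi_1(E(R))/\langle\!\langle w^4\rangle\!\rangle\cong\Z_4$;
\item $X(R)$ is diffeomorphic to $X(Q)$, where $Q$ is the $2$--twist spin of $P(-2,3,7)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa$ be the figure-eight knot, drawn as the closure of the $3$--braid $(s_1s_2^{-1})^2$, with meridian $\mu$ and longitude $\lambda$. Let $\varphi$ be the rotation through $\pi$ about the braid axis. It translates the boundary torus of the exterior of $\kappa$ by $\lambda/2$.

Let $N$ be the mapping torus of $\varphi$ on this exterior. The suspension flow is a circle action on $N$; let $t$ be the class of a generic orbit. Then $H_1(\partial N)$ has a basis $\mu,\lambda,\omega$, where $\omega$ runs once around the mapping torus and
\[
2\omega=t+\lambda.
\]
For a primitive class $s$, let $N(s)$ be the result of filling $N$ with $T^2\times D^2$ so that $s$ bounds a disk. Then $N(\mu)\cong S^1\times S^3$. Also, $N(\mu+\lambda)$ is the mapping torus of the extension of $\varphi$ to the homology sphere $Y=S^3_1(\kappa)$.

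\emph{Identifying $N(\mu+\lambda)$.} The images of $\kappa$ and of the axis in $S^3/\varphi$ form the closure of $s_1s_2^{-1}$ together with its axis. This is the two-bridge link $6^2_2$, so its components can be interchanged. The quotient $Y/\varphi$ is $1/2$--surgery on the image of $\kappa$, which is unknotted. Hence $Y/\varphi=S^3$, and the branch set is, up to mirroring, the closure of $s_1s_2^{-1}(s_1s_2)^6$. This braid is conjugate to $s_1s_2^2s_1^2s_2^7$, whose closure is $P(-2,3,7)$. By Zeeman's theorem~\cite{Zee65}, $N(\mu+\lambda)\cong X(Q)$. The mirroring is harmless, since the mapping torus of an involution has an orientation-reversing diffeomorphism.

\emph{Finding $R$.} Suppose that $s,\omega,\lambda$ is a basis, and write the filling as $D^2_s\times S^1_\omega\times S^1_\lambda$. Let $P(s)$ be the result of surgery on the loop $w=0\times S^1_\omega\times\mathrm{pt}$, with the product framing. The torus generated by $s$ and $\omega$ acts on $P(s)$. The fixed sets of the circles $s$ and $\omega$ are two-spheres with trivial normal bundles, meeting twice; they form a twin.

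On a neighborhood $S^2\times D^2$ of the sphere fixed by $s$, the circle $s$ rotates $D^2$ and the circle $\omega$ rotates $S^2$. Therefore $P(s+\omega)$ is obtained from $P(s)$ by a Gluck twist on this sphere. The square of the Gluck twist is isotopic to the identity, so $P(s)\cong P(s-2\omega)$ rel-boundary. Since $\mu+\lambda-2\omega=\mu-t$, we get
\[
N\cup P(\mu+\lambda)\cong N\cup P(\mu-t).
\]

The exterior of $\kappa$ has a $\varphi$--invariant map $f$ to the circle, of degree one on $\mu$ and zero on $\lambda$, pulled back from the exterior of the quotient knot. Extend $f$ over $N$ so that it is constant on orbits. Moving each point $x$ by $-f(x)$ under the circle action is a diffeomorphism of $N$ taking $\mu$ to $\mu-t$. So $N(\mu-t)\cong S^1\times S^3$, and $\omega$ generates its fundamental group. Surgery on such a loop gives $S^4$, with either framing.

Thus surgery on $w\subset N(\mu+\lambda)$ gives $S^4$. Let $R$ be the belt sphere. Then $X(R)=N(\mu+\lambda)$, which proves~(3). The infinite cyclic cover of $E(R)$ is $Y\times\R$ with a line removed that joins its two ends, which proves~(1).

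\emph{The group.} We have $\pi_1(E(R))=\pi_1(Y)\rtimes\langle w\rangle$. The orbit class $t$ is central, $w^4=t^2\lambda^2$, and $\lambda=\mu^{-1}$. So $\mu^2$ becomes central once $w^4$ is killed. The quotient of the figure-eight knot group by $\mu^2$ is dihedral, so the image of $\pi_1(Y)$ in $\pi_1(E(R))/\langle\!\langle w^4\rangle\!\rangle$ is solvable. This image is also perfect, hence trivial. This proves~(2).
\end{proof}

Next we record the effect of inserting $R$ on the degree. Satellite formulas for the degrees of surfaces in $S^4$, related to part~(1), were proved by Bohm and Montague~\cite{BM26}. We extend $\varepsilon$ over $E(R)$ by sending $w$ to $\varepsilon(\gamma)$. By Lemma~\ref{lem:R}(1), $(X(\gamma,R),\varepsilon)$ is admissible if and only if $(X,\varepsilon)$ is.

\begin{lemma}\label{lem:degree}
Let $(X,\varepsilon)$ be admissible, and let $\gamma\subset X$ be a framed loop.
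\begin{enumerate}
\item If $\varepsilon(\gamma)\neq0$, then $\Delta(X(\gamma,R),\varepsilon)=3\,\Delta(X,\varepsilon)$.
\item Suppose $\gamma$ lies in a rational homology ball $W\subset X$ on which $\varepsilon$ vanishes, and that $\partial W$ has a metric of positive scalar curvature. Then $\Delta(X(\gamma,R),\varepsilon)=\Delta(X,\varepsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the nontrivial double covers of $S^1\times S^2$, $S^1\times B^3$ and $E(R)$, the group $H^2(-;\Z_\varepsilon)$ vanishes. So each of these covers has exactly one real spin$^c$ structure, and the structures on $X$ correspond to those on $X(\gamma,R)$. The cover of $S^1\times S^2$ satisfies the hypotheses on $Y$ in~(D2), and its product metric has positive scalar curvature. Thus~\eqref{eq:glue} applies.

The linear involution of $S^4$ has degree one. Splitting it along $S^1\times S^2$ shows that $|d|=1$ both for the double cover of $S^1\times B^3$ and for the double branched cover of $(D^2\times S^2,0\times S^2)$. Consequently, for the double covers of $E(R)$, $X(R)\cong X(Q)$ and $E(Q)$,
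\[
|d(\widetilde E(R))|=|\deg(\widetilde X(R))|=|d(\widetilde E(Q))|=|\deg(Q)|=3.
\]
This holds for both orientations, since $X(R)$ has an orientation-reversing diffeomorphism. Now apply~\eqref{eq:glue} along $\partial\nu(\gamma)$ in $X$ and in $X(\gamma,R)$.

(2) Apply~\eqref{eq:glue} with $Z_1$ the preimage of $W$, which consists of two copies of $W$ interchanged by $\iota$. A real spin$^c$ structure on $Z_1$ is the same as a spin$^c$ structure on $W$, and real configurations on $Z_1$ are ordinary configurations on $W$. So $d(Z_1)$ is the degree of the map underlying the ordinary relative Bauer-Furuta invariant of $W$.

That map is $S^1$--equivariant, and it has degree $\pm1$ on fixed sets because $b_1(W)=b_2(W)=0$. The circle acts with weight one on the complex summands, and these have equal dimension in the source and target. Such a map has the same degree as its restriction to fixed sets. Hence $|d(Z_1)|=1$.

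The same reasoning applies to the rational homology ball $W(\gamma,R)$. Since $E(R)$ is a homology $S^1\times B^3$, the same spin$^c$ structures on $\partial W$ extend over $W$ and over $W(\gamma,R)$. The two sets of degrees therefore agree.
\end{proof}

\section{Exotic actions with a common fixed-point set}
\label{sec:main}

We now prove the main theorem. The proof uses two lemmata, which are established afterwards.

\begin{theorem}\label{thm:main}
Let $n\geq2$.
\begin{enumerate}
\item For every $k\geq2$, there are a smooth $2$--knot $K\subset S^4$ and $k$ smooth, semi-free $\Z_n$--actions on $S^4$, each with fixed-point set $K$, that are pairwise topologically equivalent and pairwise smoothly inequivalent.
\item There are infinitely many smooth, semi-free $\Z_n$--actions on $S^4$, each fixing a two-sphere, that are pairwise topologically equivalent and pairwise smoothly inequivalent.
\end{enumerate}
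\end{theorem}

\begin{proof}
Fix a prime $p$ dividing $n$, and choose $m\in\{3,5\}$ with $m\neq p$. Let $B$ be the $m$--twist spun trefoil. By Zeeman~\cite{Zee65}, $E(B)$ fibers over the circle with monodromy of order $m$. The fiber is a punctured copy $M^\circ$ of $M=S^3/\Gamma$, where $\Gamma$ is the quaternion group if $m=3$ and the binary icosahedral group if $m=5$. Thus
\[
\pi_1(E(B))=\Gamma\rtimes\langle u\rangle,
\]
where $u$ is a meridian and $u^m$ is central. Since $p$ is prime to $m$, the $p$--fold cyclic branched cover of $B$ is $S^4$, by Pao~\cite{Pao78}. Let $\rho_0$ be the deck action.

Choose a copy $W$ of $M^\circ\times I$ in the interior of $E(B)$, and a loop $\gamma\subset W$ that has order four in $\Gamma$. The region $W$ lifts to a free orbit of $\rho_0$. Frame $\gamma$ so that its lifts are trivially framed in $S^4$.

For $a\geq0$, let $W_a$ be the result of inserting $R$ along $a$ parallel copies of $\gamma$, and replace every lift of $W$ by $W_a$. By (S2), the ambient manifold is still $S^4$. So we obtain a knot action $\rho_a$ of $\Z_p$. Let $J_a$ be its fixed knot.

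Lemma~\ref{lem:sum} now gives two ways to modify a knot action of $\Z_n$.
\begin{itemize}
\item Applying $*\,\rho_a$ adds $n/p$ copies of $J_a$ to the fixed knot.
\item Applying $*\,J_a$, with $J_a$ regarded as an action of the trivial group, adds $n$ copies of $J_a$.
\end{itemize}
Given integers $a_1,\dots,a_k\geq0$ and an index $i$, define $\sigma_i$ as follows. Start with the linear knot action of $\Z_n$. Apply $*\,J_{a_i}$ once, and for each $j\neq i$ apply $*\,\rho_{a_j}$ exactly $p$ times.

\emph{The fixed-point sets.} The fixed knot of $\sigma_i$ is
\[
K=(\#^nJ_{a_1})\#\cdots\#(\#^nJ_{a_k}),
\]
which does not depend on $i$. After conjugating by diffeomorphisms, all of the $\sigma_i$ have the same fixed-point set.

\emph{Topological equivalence.} Let $\sigma^0$ be the action obtained when every $a_j$ is zero; it does not depend on $i$. Each $\sigma_i$ is obtained from $\sigma^0$ by replacing free orbits of copies of $W$ with copies of the $W_{a_j}$. By Lemma~\ref{lem:top}, applied once for each insertion, $W_a$ is homeomorphic to $W$ rel-boundary. Extending these homeomorphisms equivariantly, and by the identity elsewhere, shows that $\sigma_i$ is topologically equivalent to $\sigma^0$.

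\emph{Smooth inequivalence.} A smooth equivalence of $\Z_n$--actions restricts to one of their subgroups of order $p$. So it suffices to distinguish the manifolds $X(\sigma_i|_{\Z_p})$. Below we define a finite set of integers $\mathcal D(X)$ that depends only on the diffeomorphism type of $X$. By Lemma~\ref{lem:smooth}, there is a function $D$, independent of $a_1,\dots,a_k$, such that $D(a)\geq3^a$ and
\[
\mathcal D\bigl(X(\sigma_i|_{\Z_p})\bigr)=\{D(a_j):j\neq i\}.
\]
Choose $a_1,\dots,a_k$ so that the numbers $D(a_j)$ are distinct. Then these $k$ sets are distinct, which proves~(1).

For~(2), apply $*\,\rho_a$ once to the linear action. As above, the resulting actions are all topologically equivalent. By Lemma~\ref{lem:smooth}, the finite set $\mathcal D$ for the $a$th action contains a number that is at least $3^a$. So these actions fall into infinitely many smooth equivalence classes.
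\end{proof}

We first show that the insertions are topologically invisible.

\begin{lemma}\label{lem:top}
Let $W$ be a compact, connected $4$--manifold with finite fundamental group, and let $\gamma\subset W$ be a framed loop with $\gamma^4=1$ in $\pi_1(W)$. Then $W(\gamma,R)$ is homeomorphic to $W$ rel-boundary.
\end{lemma}

\begin{proof}
Let $c\colon E(R)\to S^1\times B^3$ be a degree-one map that is the identity on the boundary; one exists by obstruction theory. It is a $\Z[\Z]$--homology equivalence by Lemma~\ref{lem:R}(1), and it is simple because $\mathrm{Wh}(\Z)=0$. Extend it by the identity to $f\colon W(\gamma,R)\to W$.

By van Kampen's theorem and Lemma~\ref{lem:R}(2), $f$ is an isomorphism on fundamental groups. By the Mayer-Vietoris sequence with $\Z[\pi_1W]$ coefficients and the sum formula for torsion, $f$ is a simple homotopy equivalence.

A stable framing of $S^1\times B^3$, restricted to the boundary, extends over $E(R)$. So $c$ is a normal map rel-boundary. Its normal invariant lies in
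\[
[(S^1\times B^3)/\partial,\,G/\mathrm{Top}]\cong\Z,
\]
which is detected by the signature, and hence it vanishes. Choose a topological normal bordism, rel-boundary, from $c$ to the identity.

Both ends of this bordism are $\Z[\Z]$--homology equivalences, so it has a surgery obstruction in $L_5(\Z[\Z])\cong\Z$. This group is generated by the obstruction of $S^1\times E_8\to S^1\times S^4$, where $E_8$ is Freedman's closed manifold; see~\cite{Wal99,FQ90}. After summing with copies of this map along circles, we may assume that the obstruction is zero.

Extend the bordism by a product over the rest of $W$. This gives a normal bordism from $f$ to the identity. Its obstruction in $L_5^s(\Z[\pi_1W])$ is the image of the previous one, so it is zero. Five-dimensional surgery turns it into a topological $s$--cobordism rel-boundary. Finite groups are good, so this $s$--cobordism is a product~\cite[Theorem~7.1A]{FQ90}.
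\end{proof}

It remains to define $\mathcal D$. Let $\sigma$ be obtained from the linear action by finitely many operations $*\,\rho_a$ and $*\,J_a$, with possibly different values of $a$. Put $X=X(\sigma|_{\Z_p})$ and $\pi=\pi_1(X)$.

Suppose first that every $a$ is zero. In the orbit space of $\Z_p$, each operation $*\,\rho_0$ inserts $n/p$ copies of $E(B)$ along meridians. Each operation $*\,J_0$ inserts $n/p$ copies of $E(J_0)$ along loops that wind monotonically $p$ times around the meridian. Both $E(B)$ and $E(J_0)$ fiber with fiber $M^\circ$. Therefore $X$ fibers over the circle, and its fiber is a connected sum of copies of $M$. The monodromy preserves each summand coming from $*\,\rho_0$, and it permutes the summands coming from $*\,J_0$ in cycles of length $p$.

In general, $X$ is obtained from this mapping torus by replacing copies of $W$, each lying in one summand, with copies of the various $W_a$. The homeomorphism type is unchanged.

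In particular, the commutator subgroup $\pi'$ is a free product of copies of $\Gamma$, and the maximal finite subgroups of $\pi$ are the conjugates of these factors. Call such a subgroup $F$ \emph{stationary} if its $\pi'$--conjugacy class is invariant under conjugation by $\pi$. The stationary subgroups are exactly those coming from the operations $*\,\rho_a$. We call $a$ the \emph{label} of $F$.

Let $F$ be stationary. Killing every maximal finite subgroup that is not conjugate to $F$ gives a quotient
\[
q_F\colon\pi\longrightarrow\pi_F\cong\Gamma\rtimes\langle u\rangle.
\]
Consider the finitely many pairs $(H,\varepsilon)$ such that
\begin{itemize}
\item $H\leq\pi_F$ has index $m|\Gamma|/4$ and meets the commutator subgroup $\Gamma$ in a cyclic group of order four;
\item $\varepsilon\colon H\to\Z_2$ is nontrivial on that cyclic group.
\end{itemize}
Let $X_H\to X$ be the cover corresponding to $q_F^{-1}(H)$, and regard $\varepsilon$ as defined on $\pi_1(X_H)$. Topologically, $X_H$ is a mapping torus whose fiber is the connected sum of $S^3/\Z_4$ with copies of $M$. Its double cover is a mapping torus whose fiber is the connected sum of $\mathbb{RP}^3$ with copies of $M$. Both fibers are rational homology spheres, so $(X_H,\varepsilon)$ is admissible. Define
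\[
D(F)=\max_{(H,\varepsilon)}\Delta(X_H,\varepsilon),\qquad
\mathcal D(X)=\{D(F):F\text{ stationary}\}.
\]
The covers used here are specified by the abstract group $\pi$, and $\Delta$ does not depend on orientation. Hence $\mathcal D(X)$ is a diffeomorphism invariant.

\begin{lemma}\label{lem:smooth}
Let $F$ be stationary, with label $a$.
\begin{enumerate}
\item $D(F)\geq3^a$.
\item $D(F)$ depends only on $a$ and on the number of operations of each of the two kinds used to build $\sigma$. It does not depend on the labels of the other summands.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $H=\langle\gamma\rangle\times\langle u^m\rangle\cong\Z_4\times\Z$, and let $\varepsilon$ be the reduction modulo two of the first coordinate. The manifold $X$ is a homology $S^1\times S^3$, so $X_H$ is spin. Since $\varepsilon$ lifts to $\Z_4$, we have $\Delta(X_H,\varepsilon)>0$.

The summand belonging to $F$ contains $a$ copies of $E(R)$. By Lemma~\ref{lem:R}(2), the fundamental group of each copy maps onto a conjugate of $\langle\gamma\rangle$ in $\pi_F$. So each copy has a lift to $X_H$ that covers it with degree one and on whose meridian $\varepsilon$ is nonzero. Replace these $a$ lifts by copies of $S^1\times B^3$, and call the result $X'$. By Lemma~\ref{lem:degree}(1),
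\[
\Delta(X_H,\varepsilon)=3^a\,\Delta(X',\varepsilon).
\]
The left side is positive, so $\Delta(X',\varepsilon)\geq1$.

(2) Let $(H,\varepsilon)$ be any of the pairs in the definition of $D(F)$. Consider a region $W_b\subset X$ that lies in a summand other than that of $F$. Its fundamental group is killed by $q_F$. So its preimage in $X_H$ is a disjoint union of copies of $W_b$, and $\varepsilon$ vanishes on each of them.

Each copy is a rational homology ball with boundary $M\#(-M)$, which has a metric of positive scalar curvature. By Lemma~\ref{lem:degree}(2), we can undo the insertions in these copies, one at a time, without changing $\Delta(X_H,\varepsilon)$.

Thus $D(F)$ is unchanged if all insertions outside the summand of $F$ are removed. Connected sum of knots is commutative, so the remaining manifold, together with its distinguished summand, depends only on the data in the statement.
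\end{proof}

The proof shows slightly more than was claimed: the actions in Theorem~\ref{thm:main} remain smoothly inequivalent when restricted to the chosen subgroup of prime order.

\section{Actions on $1$--handlebodies that are not parted}
\label{sec:parted}

We follow the terminology of~\cite{MS25}. A submanifold is \emph{equivariant} if each of its translates is equal to it or disjoint from it. An action on a $4$--dimensional $1$--handlebody is \emph{parted} if some invariant collection of disjoint, neatly embedded $3$--balls cuts the handlebody into $4$--balls. An invariant disk is \emph{equivariantly boundary-parallel} if it has an invariant collection of bridge-balls that meet one another only along the disk.

\begin{theorem}\label{thm:parted}
\leavevmode
\begin{enumerate}
\item There is a smooth, orientation-preserving involution of $S^1\times B^3$ with no equivariant, neatly embedded, non-separating $3$--ball. In particular, it is not parted.
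\item There is a linear involution of $B^4$ with an invariant, boundary-parallel disk that is not equivariantly boundary-parallel.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $r=\operatorname{diag}(1,1,-1,-1)$ act on $B^4$, with fixed disk $\Phi$. Let $A=\{x_2=x_4=0\}$, an invariant, boundary-parallel disk. Its exterior $V$ is $S^1\times B^3$. The involution acts by $-1$ on $H^1(V)$ and fixes two disks in $V$.

The group $\pi_1((V\setminus\Phi)/r)$ is free on meridians $x,y$ of these two disks. Orient them so that they agree in $\pi_1((B^4\setminus\Phi)/r)\cong\Z$. Let $\gamma\subset(V\setminus\Phi)/r$ be a loop representing $x^2y^{-2}$. It is null-homotopic in $(B^4\setminus\Phi)/r$, and we give it the trivial framing there.

The loop $\gamma$ has two lifts to $V$. They are null-homotopic in $V$, because $x^2$ and $y^2$ lift to meridians of the fixed disks. They are trivially framed in $B^4$, and so also in $V$. Insert the spun trefoil $T$ equivariantly along the two lifts, and call the results $B'$, $V'$ and $r'$.

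Applying (S2) in the quotient shows that $(B',r')$ is equivariantly diffeomorphic to $(B^4,r)$. Applying (S2) in $V$ shows that $V'\cong S^1\times B^3$ and that $A$ is boundary-parallel in $B'$. On the other hand,
\[
G=\pi_1\bigl((V'\setminus\Fix r')/r'\bigr)=\langle x,y\rangle*_{x^2y^{-2}=\mu_T}\pi_1(E(T)).
\]

We claim that every action of $G$ on a tree, with trivial edge stabilizers and no inversions, fixes a vertex. The trefoil group is freely indecomposable and not cyclic, so it fixes a vertex $v$. Hence $x^2y^{-2}$ fixes $v$, and it fixes no other vertex. This element is not a proper power, and it is not primitive in homology, so it lies in no proper free factor of $\langle x,y\rangle$. Therefore $\langle x,y\rangle$ fixes a vertex, which must be $v$. This proves the claim.

Suppose that $\Theta\subset V'$ is an equivariant, neatly embedded, non-separating $3$--ball. Its dual class in $H^1(V')$ is nonzero and is negated by $r'$. So if $\Theta$ is invariant, then $r'$ interchanges its two sides, and we may replace $\Theta$ by a push-off. Thus we may assume that $\Theta$ is disjoint from $r'(\Theta)$, and hence from $\Fix r'$.

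Then $\Theta$ projects to an embedded ball in $(V'\setminus\Fix r')/r'$. This ball determines an action of $G$ on a tree with trivial edge stabilizers. By the claim, every loop in $V'\setminus\Fix r'$ can be homotoped off $\Theta$. This is impossible, since $\Theta$ is dual to a nonzero class.

A parting system for $V'$ would contain an equivariant, non-separating ball, which proves~(1). An invariant collection of bridge-balls for $A$, meeting only along $A$, would also meet $V'$ in such balls. This proves~(2).
\end{proof}

\section{Open Questions}
\label{sec:questions}

In Theorem~\ref{thm:main}(1), the knot $K$ depends on $k$. Our actions differ in how finitely many summands are distributed, so the method cannot give an infinite family with one fixed knot.

\begin{question}
Is some smooth $2$--knot the fixed-point set of infinitely many smoothly inequivalent $\Z_p$--actions on $S^4$?
\end{question}

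The exotic behavior above comes from an element of order four in the group of the fixed knot. For this reason it says nothing about the unknot, or about any other knot whose group is torsion-free.

\begin{question}
Is there an exotic pair of $\Z_p$--actions on $S^4$ whose fixed knots have torsion-free groups?
\end{question}

Finally, the involution in Theorem~\ref{thm:parted} has fixed points, and its obstruction is topological. The free case is the one that bears on the Unknot Linearization Conjecture.

\begin{question}
Does every free cyclic action on $S^1\times B^3$ admit an equivariant, neatly embedded, non-separating $3$--ball?
\end{question}

\end{document}
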